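\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Ea}{\mathcal{E}}
\newcommand{\Ga}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\sB}{\mathsf{B}}
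\newcommand{\sN}{\mathsf{N}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\lt}{\mathrm{l}}
\newcommand{\rt}{\mathrm{r}}
\newcommand{\Lo}{\otimes^{\mathbb{L}}}
\newcommand{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
\textbf{\LARGE Hochschild homology of quantum character stacks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
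Let $G$ be a simply connected semisimple group and $\Sigma$ a surface with boundary, carrying a bundle of Dynkin diagram automorphisms which is trivial on the boundary. Factorisation homology of $\Rep_q(G)$ quantises the stack of twisted $G$-local systems on $\Sigma$. We compute the Hochschild homology of this quantisation in all degrees, for transcendental $q$ and generic regular semisimple boundary holonomies. It is the orbifold cohomology of the classical character variety. No $\hbar$-adic completion is taken.

The proof reduces the problem along a circle to quantum Harish-Chandra bimodules and shows that only holonomies of finite order along this circle contribute. Each contribution is then identified with the character field theory of Ben-Zvi, Gunningham and Nadler for a centraliser in $G$.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we compute the Hochschild homology of the quantum character stacks of Ben-Zvi, Brochier and Jordan~\cite{BZBJ1,BZBJ2}, and of their twisted versions due to Keller and M\"uller~\cite{KM}, for generic holonomies around the boundary. The answer is the orbifold cohomology of the classical moduli space.

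Let $G$ be a simply connected semisimple complex group and $D\subset\Out(G)$ a group of diagram automorphisms. Let $\Sigma$ be an oriented surface with $r\geq1$ boundary circles and a principal $D$-bundle $\rho$ trivialised over $\partial\Sigma$. The quantum character stack
\[
\int_{(\Sigma,\rho)}\Rep_q(G)
\]
deforms the category of quasi-coherent sheaves on the stack of $\rho$-twisted $G$-local systems. Wilson loops along the boundary are central in it. Prescribing their values by a tuple $t=(t_1,\dots,t_r)$ of elements of a maximal torus gives a category $\Ca_t$. It quantises the symplectic moduli space $\Ma_t$ of local systems whose boundary holonomies are conjugate to the $t_i$.

One of the main reasons to study quantum character stacks is that they are the values on surfaces of the 4-dimensional Kapustin-Witten theory~\cite{KW,BJS}. Their Hochschild homology is then the state space of $\Sigma\times\Sone$. Its degree zero part is a skein module, and the whole of it is a derived skein module~\cite{Bai}. These state spaces are expected to be cohomology groups of classical moduli spaces~\cite{GJS,BGN,Kin}.

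For the algebraic quantisation, few of them have been computed. In degree zero there are results on $\Sigma\times\Sone$ for $SL_2$~\cite{GM,DW} and on the 3-torus in type $A$~\cite{GJV}. In all degrees, the calculations we know of concern quantum tori, their crossed products with finite groups and deformations of these~\cite{Obl,EO,EOR}, and the manifolds $\mathbb S^3$ and $\mathbb S^2\times\Sone$~\cite{Bai}. Much more is known after completing in $\hbar=\log q$. The Hochschild homology of a formal quantisation of a symplectic orbifold is its orbifold cohomology~\cite{NT,DE,NPPT}, and completed skein modules have recently been related to Donaldson-Thomas cohomology~\cite{SP}. These theorems do not determine the algebraic invariants, because completion forgets what happens at infinity. For example, the Weyl algebra $[x,y]=\hbar$ and its localisation at $1-\hbar x$ have the same completion. After inverting $\hbar$, their Hochschild homologies are the cohomologies of $\C$ and of $\C^\times$.

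\subparagraph{Summary of results and outline.}
Our main result is Theorem~\ref{thm:main}. Let $q$ be transcendental and let $t$ be generic in the sense of Definition~\ref{def:generic}, which is an explicit Zariski open condition. Then $\Ma_t$ is a smooth Deligne-Mumford stack, of dimension $d$ say, and for all $i$
\[
\HH_i(\Ca_t)\;\cong\;\bigoplus_{s}\rH^{d_s-i}(\Ma_{t,s})\;=\;\rH^{d-i}_{\mathrm{orb}}(\Ma_t)\ .
\]
Here $s$ runs over the $D$-fixed conjugacy classes of finite order in $G$, and $\Ma_{t,s}$ is the analogous moduli space for the centraliser $G_s$, of dimension $d_s$. The theorem holds in every genus and every Lie type. To our knowledge it is new already for $G=SL_2$ and trivial $D$ in genus at least two. For $G=SL_n$ it recovers the Betti numbers of parabolic Hitchin systems from the quantum group, see Example~\ref{ex:sln}.

In Section~\ref{sec:setup} we set up the monoidal category $\Ha$ of quantum Harish-Chandra bimodules and describe it locally over its central characters. Away from a countable set of points it reduces to a Levi subgroup. Near an element $s$ of finite order it becomes the category of classical Harish-Chandra bimodules for $G_s$. The first description is a form of the dynamical twist~\cite{EV,DM,KS}, and the second is built from Enriquez's cyclotomic associator~\cite{Enr}.

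In Section~\ref{sec:reduction} we express $\HH_*(\Ca_t)$ through string-nets on $\Sigma$ labelled by $\Ha$. In Section~\ref{sec:classical} we evaluate the same string-net complex for classical Harish-Chandra bimodules. This is a chain-level version of a theorem of Ben-Zvi, Gunningham and Nadler~\cite{BGN}, and we include a proof in the form we need.

Section~\ref{sec:localisation} contains the key step, a localisation theorem which replaces any analysis at infinity. It says that the string-net complex is the direct sum of its completions at the elements of finite order.

\subparagraph{Relation to topological field theories.}
The character field theory of~\cite{BGN} is the 3-dimensional theory defined by classical Harish-Chandra bimodules. It was proposed there as a model for a dimensional reduction of Kapustin-Witten theory. Theorems~\ref{thm:localisation} and~\ref{thm:main} make this precise on surfaces with generic point defects. The reduction of the quantum character theory along a circle is a sum of character field theories, one for each $s$. A parallel sum over loops of finite order was found by Kinjo~\cite{Kin} in Donaldson-Thomas theory. We do not treat closed surfaces without defects, non-generic $t$, or algebraic values of $q$.

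\section{Setup}\label{sec:setup}

In this section we introduce the classical and quantum moduli spaces and the categories of Harish-Chandra bimodules which mediate between them.

We fix a pinning of $G$, with maximal torus $T$ of rank $l$, Weyl group $W$ and weight lattice $\Lambda$. The group $D$ acts by pinned automorphisms. We work over $\kk=\C((\hbar))$ and put $\kk^\circ=\C[[\hbar]]$ and $q=e^\hbar$. Tensor products are algebraic unless stated otherwise, so $\kk$ merely serves as a field containing a transcendental $q$. For $\mu\in\Lambda_\Q$, the point $q^\mu\in T(\kk^\circ)$ is defined by $(q^\mu)^\beta=q^{(\mu,\beta)}$.

The surface $\Sigma$ is compact, connected and not a disk. We present it as a disk with $m=2g+r-1$ bands, the $j$-th band being labelled by $d_j\in D$ as in~\cite[Section 3.2]{KM}. The $2m$ arcs of $\partial\Sigma$ which lie on the disk are called \emph{corners}. Shrinking $D$, we assume that the $d_j$ generate $D$.

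\subsection{Character stacks with prescribed boundary holonomy}

Let $G'\supset T$ be a $D$-stable connected reductive subgroup of $G$. A twisted $G'$-local system is a lift of $\rho$ to $G'\rtimes D$. These form the stack $\Loc_{G'}(\Sigma)=G'^{\,m}/G'$, where $G'$ acts by twisted conjugation. The boundary holonomies give a map $\Loc_{G'}(\Sigma)\to(T/W)^r$.

\begin{definition}\label{def:generic}
A tuple $t\in T(\C)^r$ is \emph{generic} if every $t_i$ is regular and
\[
\prod_{i=1}^r\varpi(w_it_i)\neq1
\]
for all $w_1,\dots,w_r\in W$ and every weight $\varpi$ which is the sum of a $D$-orbit of fundamental weights.
\end{definition}

From now on $t$ is generic. Let $\Theta$ be the set of elements $s=\exp(2\pi ia)$, where $a$ is a $D$-fixed rational point of the closed fundamental alcove. It is a set of representatives for the $D$-fixed conjugacy classes of finite order. For $s\in\Theta$ the centraliser $G_s$ is connected and $D$-stable. We write $\Ma_{t,s}$ for the fibre of $\Loc_{G_s}(\Sigma)$ over $t$, and $\Ma_t=\Ma_{t,1}$.

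\begin{lemma}\label{lem:geometry}
The points of $\Ma_t$ have finite automorphism groups. The map $\Loc_{G_s}(\Sigma)\to(T/W)^r$ is smooth over $t$, so $\Ma_{t,s}$ is smooth of dimension $d_s=(m-1)\dim G_s-rl$. The inertia stack of $\Ma_t$ is $\bigsqcup_{s\in\Theta}\Ma_{t,s}$.
\end{lemma}

\begin{proof}
An automorphism group centralises the first boundary holonomy, so it lies in a torus. If it is infinite it contains a cocharacter $\nu\neq0$, which we conjugate to be dominant. Each $d\nu$ with $d\in D$ is dominant and conjugate to $\nu$, hence equal to it. So the monodromy lies in $Z_G(\nu)\rtimes D$. One of the weights $\varpi$ of Definition~\ref{def:generic} is a character of this group. It is trivial on the product of the boundary holonomies, which contradicts genericity.

Thus $\rH^0(\Sigma;\ad)=0$, also for $G_s$, and dually $\rH^2(\Sigma,\partial\Sigma;\ad)=0$. Hence $\rH^1(\Sigma;\ad)\to\rH^1(\partial\Sigma;\ad)=\ft^r$ is onto, which is the smoothness. Finally, the conjugacy class of an automorphism is $D$-fixed, and an automorphism conjugate to $s$ is the same as a reduction to $G_s\rtimes D$.
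\end{proof}

In particular $\Ma_{t,s}$ is empty unless $Z(G_s)^D$ is finite, that is, unless $a$ is a vertex of the $D$-fixed part of the alcove.

\subsection{Quantum character stacks}

Let $\Aa$ be the semisimple ribbon category of finite-dimensional $U_q(\fg)$-modules of type 1, with its $D$-action~\cite[Section 2.3]{KM}. We use $\Aa$-skein modules, with the rule that labels change by $d_j$ at one end of the $j$-th band. Gluing 3-manifolds along a surface corresponds to the coend over its skein category~\cite{Wal,GJS}.

Let $\Ca$ be the skein category of $(\Sigma,\rho)$. Its objects are those of $\Aa$, placed in the disk, and its morphisms are skeins in $\Sigma\times[0,1]$. Cutting the bands identifies $\Ca$ with the category of free modules over the algebra $a_P^{d_1,\dots,d_m}$ of~\cite[Section 3.2]{KM}. So its cocompletion is $\int_{(\Sigma,\rho)}\Rep_q(G)$; compare~\cite{Coo}. Loops along $\partial\Sigma$ make $\Ca$ linear over
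\[
A\coloneqq\big(\kk[\Lambda]^W\big)^{\otimes r}\ .
\]

\begin{definition}
The \emph{quantum character stack with boundary holonomy $t$} is $\Ca_t\coloneqq\kk_t\Lo_A\Ca$, where $\kk_t$ is the residue field of $A$ at $t$.
\end{definition}

\begin{remark}\label{rem:field}
The category $\Ca$ is defined over $\Q(q^{1/N})$ for some $N$. Hence the dimension of $\HH_i(\Ca_t)$ is the same over $\kk$ as for any complex number $q$ transcendental over $\Q(t)$. If the coordinates of $t$ are algebraically independent over $\Q$, then specialising at $t$ is a flat base change, and $\Ca_t$ is the ordinary quotient of $\Ca$.
\end{remark}

\subsection{Harish-Chandra bimodules}

We treat two cases in parallel.
\begin{itemize}
\item[(q)] Here $G'=G$. The algebra $U$ is the subalgebra of the simply connected form of $U_q(\fg)$ generated by the $E_i$, $F_iK_i$ and $K_{2\lambda}$, $\lambda\in\Lambda$. It is a left coideal subalgebra containing the ad-locally finite part. We put $\TT=T_\kk$ and write $x+\mu$ for $xq^{2\mu}$.
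\item[(c)] Here $G'=G_s$ for some $s\in\Theta$, $U=U(\fg')\otimes\kk$ and $\TT=\ft^*_\kk$.
\end{itemize}
Let $W'$ be the Weyl group of $G'$. Let $\Ha$ have as objects the finite-dimensional (quantum) $G'$-modules, and as morphisms $V\to V'$ the natural transformations $V\otimes-\to V'\otimes-$ of endofunctors of the category of $U$-modules. This is the category of free Harish-Chandra bimodules. It is pivotal and carries a $D$-action. When the two cases have to be distinguished, we write $\Ha$ in case (q) and $\Ha^\cl_s$ in case (c).

In case (q) the locally finite part is the reflection equation algebra. So $\Ha$ is the skein category of the annulus, with the tensor product given by nesting annuli~\cite{BZBJ2}. As a monoidal category it is obtained from $\Aa$ by adjoining automorphisms $\xi_V$, in which the strand $V$ runs once around the annulus. They are natural for morphisms in $\Aa$ and subject to
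\begin{equation}\label{eq:coil}
\xi_{V\otimes V'}=\xi_V\otimes\xi_{V'}\ ,\qquad \xi_V\otimes\id_{V'}=\sigma_{V',V}\circ(\id_{V'}\otimes\xi_V)\circ\sigma_{V,V'}\ ,
\end{equation}
where $\sigma$ is the braiding~\cite[Section 2]{MS}.

An element $z$ of $Z\coloneqq\End_\Ha(1)$ acts on $\Ha(V,V')$ in two ways, as $z^\lt=z\otimes\id$ and as $z^\rt=\id\otimes z$. Duality exchanges them, so every statement about one action has a counterpart for the other. We use the following theorems. They are due to Harish-Chandra, Kostant and Duflo in case (c)~\cite[Chapters 7 and 8]{Dix}, and to Joseph and Letzter in case (q)~\cite{JL1,JL2}.
\begin{itemize}
\item[(H1)] $Z=\kk[\TT]^{W'}$, and $\Ha(V,V')$ is a projective $Z$-module of rank $\dim\Hom_T(V,V')$. In case (q) the loop labelled $V$ corresponds to the character of $V$.
\item[(H2)] Let $x$ be a point of $\TT$ over any field extension $\kk_x$ of $\kk$. Let $M_x$ be the Verma module of highest weight $x-\varrho$, where $\varrho$ is half the sum of the positive roots of $G'$. Then $\Ha(V,V')\otimes_Z\kk_x\to\Hom(V\otimes M_x,V'\otimes M_x)$ is injective.
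\end{itemize}
Since $V\otimes M_x$ is filtered by the $M_{x+\mu}$, it follows that
\begin{equation}\label{eq:support}
\prod_\mu\big(z^\lt-z(x+\mu)\big)=0\quad\text{in }\Ha(V,V)\ .
\end{equation}
Here $\mu$ runs over the weights of $V$ with multiplicity, and the coefficients, which are invariant functions of $x$, act on the right. In words, the central characters on the two sides of a strand differ by a weight.

\begin{lemma}\label{lem:regular}
In case (q), let $y\in T(\C)$ be regular. Then $\HH_i(\Ha\otimes_Z\kk_y)=0$ for $i>0$.
\end{lemma}

\begin{proof}
The stabiliser of $y$ in $W$ is trivial. Reducing modulo $\hbar$ shows that the points $y+\mu$ are pairwise non-conjugate. So $V\otimes M_y=\bigoplus_\mu V_\mu\otimes M_{y+\mu}$, with no maps between different summands. By (H1) and (H2), $\Ha\otimes_Z\kk_y$ is a full subcategory of the semisimple category of $\Lambda$-graded vector spaces.
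\end{proof}

\subsection{Parabolic restriction}

Call $\beta\in\Lambda$ \emph{resonant} at a point $x$ of $\TT$ if $x^\beta\in q^\Q$ in case (q), or $(x,\beta)\in\Q$ in case (c). The resonant weights form a subgroup of $\Lambda$.

Let $\nu$ be a $D$-invariant cocharacter which is dominant for $G'$, and put $L=Z_{G'}(\nu)$. Let $\TT_\nu\subset\TT$ be the set of points at which all resonant weights are orthogonal to $\nu$. It is the complement of countably many hypersurfaces, and it is stable under $\Lambda$, $W_L$ and $D$. For $x\in\TT_\nu$, $w\in W'$ and $d\in D$ we have
\begin{equation}\label{eq:stabiliser}
wd\,x\in x+\Lambda\quad\Longrightarrow\quad w\in W_L\ .
\end{equation}
Indeed, $\beta-(wd)^{-1}\beta$ is then resonant for every $\beta$, so $wd$ fixes $\nu$.

The Levi subalgebra $U_L\subset U$ defines a category $\Ha_L$. We identify $Z_L=\End_{\Ha_L}(1)$ with $\kk[\TT]^{W_L}$ using the same shift $\varrho$. Statements (H1) and~\eqref{eq:support} hold for $\Ha_L$, because after a finite free central extension $U_L$ is the tensor product of the algebra for $[L,L]$ with a commutative one. Let $Z_\nu=\kk[\TT_\nu]^{W_L}$. This is a localisation of $Z_L$, and it is flat and unramified over $Z$ by~\eqref{eq:stabiliser}. Put $\Ha_\nu=\Ha_L\otimes_{Z_L}Z_\nu$.

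\begin{proposition}\label{prp:levi}
Restriction of modules extends to a $D$-equivariant monoidal functor $\Ha\to\Ha_\nu$, which induces isomorphisms $\Ha(V,V')\otimes_ZZ_\nu\cong\Ha_\nu(V,V')$.
\end{proposition}

\begin{proof}
Call a $U_L$-module \emph{local} if the action of $Z_L$ extends to $Z_\nu$. By~\eqref{eq:support}, local modules are stable under tensoring with finite-dimensional ones. The morphisms of $\Ha_\nu$ are the natural transformations on local modules. Let $I$ denote parabolic induction from $U_L$ to $U$. The ring $Z$ acts on $I(E)$ through $Z\subset Z_L$. We use the following observation twice.
\begin{itemize}
\item[$(*)$] If $x\in\TT_\nu$ and $\langle\mu,\nu\rangle\neq0$, then $x$ and $x+\mu$ are not conjugate under $W'$.
\end{itemize}
This holds because a conjugating element would lie in $W_L$ by~\eqref{eq:stabiliser}, and $W_L$ preserves the coordinate in the direction of $\nu$.

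First, $I$ is fully faithful on local modules. The module $I(E)$ is graded by $\nu$-degree, with $E$ in degree zero. Every other component is a quotient of $Y\otimes E$ for a finite-dimensional $L$-module $Y$ of non-zero degree. On a vector in such a component which is killed by the nilradical, an element $z\in Z$ acts both as $z^\lt$ and as $z^\rt$. By~\eqref{eq:support} and $(*)$ the differences $z^\lt-z^\rt$ generate the unit ideal. So the vector is zero.

Second, $V\otimes I(E)$ has a natural filtration with quotients $I(V_a\otimes E)$, where the $V_a$ are the eigenspaces of $\nu$. Let $Z\otimes Z_\nu$ act on it, the second factor acting through $E$. By $(*)$ these quotients have disjoint supports. So the filtration splits uniquely, and $V\otimes I(E)\cong I(V\otimes E)$.

Transporting natural transformations along $I$ now gives a monoidal functor, and all steps commute with $D$. The map $\Ha(V,V')\otimes_ZZ_\nu\to\Ha_\nu(V,V')$ is a map of projective modules of equal rank. It is injective on every fibre by (H2), since $I$ takes Verma modules to Verma modules. Hence it is an isomorphism.
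\end{proof}

Every object of $\Ha_\nu$ is a summand of an object coming from $\Ha$. We give $\Ha_\nu$ the pivotal structure transported from $\Ha$.

\begin{lemma}\label{lem:dimension}
Let $\chi$ be a one-dimensional $L$-module of weight $\varpi$. Its left dimension in $\Ha_\nu$ has the form $c\,u(x+\varpi)/u(x)$, with $u\in Z_\nu^\times$ and $c\in q^\Q$.
\end{lemma}

\begin{proof}
Let $V$ be the simple module with extremal weight $\varpi$. Generically, $\chi$ is the summand of $V$ on which $z^\lt=z(x+\varpi)$. For a Zariski dense set of dominant $\lambda$, the corresponding idempotent is regular at $\lambda+\varrho$ and projects $V\otimes V(\lambda)$ onto $V(\lambda+\varpi)$. Its partial trace over $V$ is the ratio of the (quantum) dimensions of $V(\lambda+\varpi)$ and $V(\lambda)$. By Weyl's formula we can take for $u$ the product of the $x^\alpha-1$, respectively $(x,\alpha)$, over the positive roots $\alpha$ of $G'$ outside $L$.
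\end{proof}

\subsection{Completion at elements of finite order}

In case (q) let $Z^\circ=\kk^\circ[\Lambda]^W$. For $s\in\Theta$ let $R^\circ=R_s^\circ$ be its completion at the point $\hbar=0$, $x=s$. In case (c) put $\eta=\hbar x$ and $Z^\circ=\kk^\circ[\eta]^{W'}$, and let $R^\circ$ be the completion at $\hbar=0$, $\eta=0$. In both cases $Z^\circ$ is a polynomial ring over $\kk^\circ$, and $R=R^\circ[\hbar^{-1}]$ is flat over $Z=Z^\circ[\hbar^{-1}]$.

Translations by weights are the identity modulo $\hbar$. By~\eqref{eq:support}, the image of $Z^\circ\otimes Z^\circ$ in $\Ha(V,V)$ is therefore finite over both factors, and its two completions agree. So
\[
\widehat\Ha(V,V')\coloneqq R\otimes_Z\Ha(V,V')=\Ha(V,V')\otimes_ZR
\]
defines a pivotal category with $D$-action. We denote it by $\widehat\Ha_s$ in case (q) and by $\widehat\Ha_s^\cl$ in case (c).

\begin{proposition}\label{prp:local}
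Restriction of representations to $G_s$ extends to a fully faithful $D$-equivariant monoidal functor $\widehat\Ha_s\to\widehat\Ha^\cl_s$ which identifies the two rings $R^\circ$. The two pivotal structures differ by $u^\lt/u^\rt$ for a unit $u\in R$.
\end{proposition}

\begin{proof}
The morphism spaces of $\widehat\Ha_s^\cl$ have the lattices
\[
\widehat\Ha^\circ(V,V')=\prod_{n\geq0}\hbar^n\big(\Hom(V,V')\otimes U(\fg_s)_{\leq n}\big)^{G_s}\ ,
\]
which are finite over $R^\circ$. Modulo $\hbar$ they form the symmetric monoidal category of free equivariant sheaves on the formal neighbourhood of $0$ in $\fg_s$.

By Drinfeld's theorem~\cite{Dri}, the $\kk^\circ$-form of $\Aa$ is equivalent to $\Rep(G)[[\hbar]]$ with the KZ associator. Since $\fg$ and $\wedge^2\fg$ have no invariants, an equivalence reducing to the identity is unique up to unique isomorphism. It is therefore $D$-equivariant.

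Let $C$ be the quadratic Casimir element of $\fg_s$ for the restricted form, and let $\Omega$ be the Casimir tensor of $\fg$. Enriquez~\cite{Enr} constructs from the cyclotomic KZ equation of $\operatorname{Ad}_s$ an element $\Psi\in\big(U(\fg)^{\otimes2}\otimes U(\fg_s)\big)[[\hbar]]$; see also~\cite{Bro}. It is a universal non-commutative power series in $\hbar(C^\lt-C^\rt)$, placed on the inner strand, and in the elements $\hbar(\operatorname{Ad}_s^k\otimes\id)\Omega$. It equals $1$ when the latter are set to zero. It satisfies the mixed pentagon equation, and the octagon equation with respect to
\[
\xi_V=s|_V\cdot q^{C^\lt-C^\rt}\ .
\]
The pentagon says that $\Psi$ is a tensor structure on the restriction functor from $\Aa$. The octagon is the second relation in~\eqref{eq:coil}, and the first relation is evident. We obtain a $D$-equivariant monoidal functor $\Ha\to\widehat\Ha_s^\cl$. It maps the $\kk^\circ$-form of $\Ha$ into $\widehat\Ha^\circ$, and $\Psi\equiv1$ modulo $\hbar\widehat\Ha^\circ$. Modulo $\hbar$ the functor is thus the pullback
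\[
\big(\Hom(V,V')\otimes\mathcal O(G)\big)^G\longrightarrow\big(\Hom(V,V')\otimes\C[[\fg_s]]\big)^{G_s}
\]
along $\eta\mapsto s\exp(2\eta)$. This map has dense image, because the conjugacy class of $s$ is closed and $G_s$ is a transversal slice to it.

For $V=V'=1$ we get a surjection between the two rings $R^\circ$. They are regular of the same dimension, so it is an isomorphism. In general, Nakayama's lemma shows that $\widehat\Ha_s(V,V')\to\widehat\Ha_s^\cl(V,V')$ is onto. Both sides are projective of the same rank by (H1), so it is bijective.

The pivotal structures differ by a monoidal automorphism $a$ of the identity functor, and $a\equiv1$ modulo $\hbar\widehat\Ha^\circ$. Apply Proposition~\ref{prp:levi} with $L=T$ and extend scalars to the fraction field of $\kk^\circ[[\eta]]$. Then $a$ acts on the weight $\mu$ by a scalar $a_\mu$. We have $a_{w\mu}=w(a_\mu)$ for $w\in W'$, and $a_{\mu+\mu'}(\eta)=a_\mu(\eta+\hbar\mu')\,a_{\mu'}(\eta)$. The element $(a_\mu-1)/\hbar$ is integral over $R^\circ$, so it lies in $\kk^\circ[[\eta]]$.

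For a basis $\mu_i$ of $\Lambda$, write translation by $\hbar\mu_i$ as $1+\hbar\partial_i\epsilon_i$, where $\epsilon_i=(e^{\hbar\partial_i}-1)/(\hbar\partial_i)$ is invertible. The cocycle identity says that the series $\epsilon_i^{-1}(\hbar^{-1}\log a_{\mu_i})$ are the components of a closed 1-form. Let $v$ be its unique primitive vanishing at $\eta=0$. It is $W'$-invariant and satisfies $v(\eta+\hbar\mu)-v(\eta)=\log a_\mu$. Take $u=e^v$.
\end{proof}

\section{Reduction along the circle}\label{sec:reduction}

In this section we express $\HH_*(\Ca_t)$ in terms of the pivotal category $\Ha$ alone, with no reference to the braiding of $\Aa$.

\subsection{String-net complexes}

Let $\Ha$ be any pivotal linear category with $D$-action. Draw $n+1$ parallel arcs across each band. They cut $\Sigma$ into a polygon and $mn$ rectangles. Let $\sN_n$ be the direct sum, over all labellings of the arcs by objects, of the tensor product of the morphism spaces attached to the pieces. A rectangle carries $\Ha(V,V')$. The polygon carries
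\[
M(V_1,V_1',\dots,V_m,V_m')=\Ha(1,X_1\otimes\dots\otimes X_{2m})\ ,
\]
where the two ends of the $j$-th band contribute the factors $V_j^\vee$ and $d_j^{-1}V_j'$. Erasing and doubling arcs make $\sN=\sN(\Ha)$ a simplicial vector space. It is a bar construction, so
\begin{equation}\label{eq:tor}
\rH_*(\sN)=\Tor^\Ea_*(M,\Delta)\ ,
\end{equation}
where $\Ea=(\Ha^{\mathrm{op}}\otimes\Ha)^{\otimes m}$ and $\Delta$ is the diagonal bimodule.

The ends of the arcs cut a collar of $\partial\Sigma$ into rectangles. The same construction for the collar gives $\sB=\sB^1\otimes\dots\otimes\sB^r$. Each $\sB^i$ is an edgewise subdivision of the cyclic bar construction $\CC(\Ha)$, so $\rH_*(\sB^i)=\HH_*(\Ha)$. Nesting collars, that is, the tensor product of $\Ha$, makes $\sB$ a simplicial algebra and $\sN$ a left $\sB$-module. Explicitly, collar labels $Y,Y'$ on the two sides of a band turn a label $V$ into $Y\otimes V\otimes Y'^{\vee}$. The collar morphisms at the corners are inserted into the polygon by means of coevaluations.

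In particular $Z=\End(1)$ acts on $\sN$ at every corner. We fix a corner on the first boundary circle and use it to regard $Z$ as a subalgebra of $\sB^1$.

To make these constructions strictly functorial for equivariant pivotal functors, we tacitly replace objects by words in objects, their iterated duals and their $D$-translates. Adding direct summands of objects does not change the homology.

\begin{remark}\label{rem:pivotal}
Neither $\sN$ nor $\sB$ involves the pivotal structure $p$. It enters only in the action, where it identifies a collar label with its double dual at some of the corners. Suppose $p$ is multiplied by a $D$-invariant monoidal automorphism $a$ of the identity. Then the action is precomposed with the automorphism of $\sB$ which multiplies the morphism at each corner by a fixed integer power of $a$.
\end{remark}

For a completed category $\widehat\Ha$ we define $\widehat\sN$ and $\widehat\sB^i$ with completed tensor products. This means that a product of $k$ morphism spaces of $\Ha$ is base changed from $Z^{\otimes k}$ to
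\[
R^{(k)}=(R^\circ\mathbin{\widehat\otimes}_{\kk^\circ}\cdots\mathbin{\widehat\otimes}_{\kk^\circ}R^\circ)[\hbar^{-1}]\ .
\]
We put $\widehat\sB=\widehat\sB^1\otimes\dots\otimes\widehat\sB^r$.

\begin{definition}
Let $\Ha$ be as in case (q) or (c). Sending the character of a $G$-module $V$ to $[\id_V]\in\HH_0(\Ha)$ defines an algebra map $A\to\rH_0(\sB)$. We put
\[
\delta=\kk_t\otimes_A\rH_0(\sB)\ ,\qquad\sX(\Ha)=\delta\Lo_\sB\sN\ .
\]
The complex $\sX(\widehat\Ha)$ is defined in the same way from $\widehat\sB$ and $\widehat\sN$.
\end{definition}

\subsection{Hochschild homology in terms of string-nets}

\begin{proposition}\label{prp:reduction}
In case (q) we have $\HH_*(\Ca_t)\cong\rH_*(\sX(\Ha))$. Moreover, on each element of $\rH_*(\sB)$ the left and right actions of $A$ satisfy~\eqref{eq:support} for some module $V$ over $G^r$.
\end{proposition}

\begin{proof}
Let $\gamma_j$ be an arc across the $j$-th band. Along each $\gamma_j\times\{\mathrm{pt}\}$, drill $n+1$ thin parallel tunnels out of $\Sigma\times\Sone$, arranged on a line in the normal disk. Let $\overline\sN_n$ be the skein module of the result. Let $\overline\sB_n$ be the skein algebra of the punctured tori which remain of $\partial\Sigma\times\Sone$. Filling and doubling tunnels make $\overline\sB$ a simplicial algebra and $\overline\sN$ a module over it. Rotating the normal disks does not change this pair up to isomorphism, so we may use two different positions of the tunnels.

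First place the tunnels next to each other along the band. The complement of a tunnel in the annulus $\text{arc}\times\Sone$ through it is a disk. Cutting along these disks leaves the products of the pieces of $\Sigma$ with $\Sone$, whose skein modules are morphism spaces of $\Ha$. So $\overline\sN$ and $\overline\sB$ are the versions of $\sN$ and $\sB$ in which the sums over labels are replaced by coends over $\Aa$. Since $\Aa$ is semisimple, the bar resolution relative to $\Aa$ is projective. Hence the quotient map $(\sB,\sN)\to(\overline\sB,\overline\sN)$ is a quasi-isomorphism.

Now place the tunnels above each other in the direction of $\Sone$, and widen them to the full length of the band. What remains consists of $n+1$ slices $\Sigma\times[0,1]$, joined cyclically along the central disk. So $\overline\sN$ is also the cyclic bar construction of $\Ca$ relative to $\Aa$. The boundary loops in the slices define an algebra map $\CC(A)\to\overline\sB$, and $\overline\sN\simeq\CC(\Ca)$ as $\CC(A)$-modules. The functor $\CC$ commutes with tensor products and geometric realisations. Therefore
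\begin{equation}\label{eq:fubini}
\CC(\Ca_t)\simeq\kk_t\Lo_{\CC(A)}\overline\sN\simeq\big(\kk_t\Lo_{\CC(A)}\overline\sB\big)\Lo_{\overline\sB}\overline\sN\ .
\end{equation}

It remains to identify the first factor. In the $i$-th torus, join the punctures at each height to one long slit, leaving out a single corner. The skein algebra of the slit torus is the relative cyclic bar construction of the skein category of the collar, which is another copy of $\Ha$. Including the slit torus in the punctured torus gives a map $\CC(\Ha)\to\overline\sB^i$. It is linear over the boundary loops on both sides.

This map is a quasi-isomorphism. To see this, cut both tori along the circle $\Sone$ over the omitted corner. Both complexes then take the form $\Ha\otimes_{\Ha^{\mathrm{op}}\otimes\Ha}P$. For the slit torus, shrinking and rotating the slits shows that $P$ is the relative bar resolution of the diagonal bimodule. For the punctured torus, $P$ is a tensor power over $\Ha$ of this resolution. The inclusion is a map of projective resolutions compatible with the augmentations, which proves the claim.

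The second assertion of the proposition follows. By (H1) it also follows that the first factor in~\eqref{eq:fubini} is $\bigotimes_i\CC(\kk_{t_i}\otimes_Z\Ha)$. By Lemma~\ref{lem:regular} its homology is concentrated in degree zero, where it is $\delta$.
\end{proof}

\subsection{Base change}

\begin{lemma}\label{lem:basechange}
In cases (q) and (c) the following natural maps are quasi-isomorphisms:
\begin{enumerate}
\item $R\otimes_Z\sN\to\widehat\sN$ and $R\otimes_Z\sB^i\to\widehat\sB^i\leftarrow\sB^i\otimes_ZR$;
\item $Z_\nu\otimes_Z\sN(\Ha)\to\sN(\Ha_\nu)\leftarrow Z_\nu\otimes_{Z_L}\sN(\Ha_L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use primes for the objects in~\eqref{eq:tor} attached to the larger category, so that $Z'$ is $R$ or $Z_\nu$. In the completed case $\Ea'=R^{(2m)}\otimes_{Z^{\otimes2m}}\Ea$. Formula~\eqref{eq:tor} still holds there. Indeed, the completed bar resolution has the usual contracting homotopy, and its terms are flat because $R^{(k)}$ is flat over $R^{(2m)}$ for $k\geq2m$.

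In all cases $M'=Z'\otimes_ZM$. Flatness gives
\[
Z'\otimes_Z\Tor^\Ea(M,\Delta)=\Tor^\Ea(M',\Delta)=\Tor^{\Ea'}(M',\Ea'\otimes_\Ea\Delta)\ .
\]
For the completion we have $R^{(2m)}\otimes_{Z^{\otimes2m}}Z^{\otimes m}=R^{(m)}$, and hence $\Ea'\otimes_\Ea\Delta=\Delta'$. This proves the claim for $\widehat\sN$. For $\widehat\sB^i$, use the same argument with $M$ replaced by the diagonal bimodule. It also applies to the localisation $Z_L\subset Z_\nu$.

For $Z\subset Z_\nu$ we have $Z_\nu\otimes_ZZ_\nu=Z_\nu\times Z''$, where $Z''$ is supported on pairs $(x,wx)$ with $w\notin W_L$. So $\Ea'\otimes_\Ea\Delta$ is the sum of $\Delta'$ and of terms which involve $Z''$ for some band $j$. By~\eqref{eq:support}, the module $M'$ is supported on pairs which differ by $W_L$, $d_j$ and a translation. These two supports are disjoint by~\eqref{eq:stabiliser}. So the extra terms do not contribute.
\end{proof}

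\begin{corollary}\label{cor:local}
For every $s\in\Theta$ we have $\sX(\widehat\Ha_s)\simeq\sX(\widehat\Ha_s^\cl)$.
\end{corollary}

\begin{proof}
Every $G_s$-module is a summand of a $G$-module. So Proposition~\ref{prp:local} identifies $\widehat\sB$, $\widehat\sN$ and the images of $A$ on the two sides. By Remark~\ref{rem:pivotal}, the two actions differ by an automorphism of $\widehat\sB$. On each $\rH_0(\widehat\sB^i)$ it is conjugation by a power of $u$. Twisting by it does not change the isomorphism class of a module concentrated in degree zero, such as $\delta$.
\end{proof}

\section{The classical string-net complex}\label{sec:classical}

In this section we evaluate $\sX$ in case (c). The category $\Ha_s^\cl$ is defined over $\C$, and we work over $\C$ throughout the section. We filter all morphism spaces by the order filtration of $U(\fg')$, where $G'=G_s$. We also replace $\sN$ and $\sB$ by their quasi-isomorphic versions relative to $\Rep(G')$. Then $A$ maps to $\sB$ as a constant simplicial algebra, in order zero.

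The category $\gr\Ha$ is the symmetric monoidal category of free equivariant sheaves on $(\fg')^*$. By the Peter-Weyl theorem, $\gr\sN_n$ consists of the gauge invariant functions of one element of $G'$ for each arc and one element of $(\fg')^*$ for each piece. In other words,
\[
\gr\sN=\Gamma\big(\Loc_{G'}(\Sigma),\Sym C_\bullet(\Sigma;\ad)\big)\ ,\qquad\gr\sB=\Gamma\big(\Loc_{G'}(\partial\Sigma),\Sym C_\bullet(\partial\Sigma;\ad)\big)\ .
\]
These are simplicial commutative algebras, and the action is induced by $\partial\Sigma\subset\Sigma$.

Put $\sN_t=\C_t\Lo_A\sN$ and $\sB_t=\C_t\Lo_A\sB$. The fibre of $\Loc_{G'}(\partial\Sigma)$ over $t$ is a union of copies of $BT^r$, indexed by the tuples $t'$ of $G'$-conjugacy classes lying over $t$. By Lemma~\ref{lem:geometry} the fibre of $\Loc_{G'}(\Sigma)$ is the smooth stack $\Ma_{t,s}$, and $\rH_0(\Sigma;\ad)=0$ on it. Therefore
\begin{equation}\label{eq:graded}
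\rH_*(\gr\sB_t)=\bigoplus_{t'}\Sym(\ft^r)\otimes\wedge^*(\ft^r)\ ,\qquad\rH_*(\gr\sN_t)=\Gamma\big(\Ma_{t,s},\wedge^*\rH_1(\Sigma;\ad)\big)\ .
\end{equation}

\begin{lemma}\label{lem:delta}
We have $\gr\delta=\bigoplus_{t'}\Sym(\ft^r)$.
\end{lemma}

\begin{proof}
The module $\delta$ is a tensor product over the boundary circles, so we treat one factor. It splits as $\bigoplus_{t'}\delta_{t'}$, and $\gr\delta_{t'}$ is a quotient of $\Sym(\ft)$ by~\eqref{eq:graded}. A proper quotient grows more slowly than $Z$. So it suffices to show that $Z\to\delta_{t'}$ is injective.

Since $\Rep(G')$ is a module category over $\Ha$, the algebra $\HH_0(\Ha)$ acts on class functions on $G'$. The class $[\id_V]$ multiplies by the character of $V$, and $z\in Z$ multiplies the irreducible character $\chi_\lambda$ by $z(\lambda+\varrho)$. If $z$ maps to zero in $\delta_{t'}$, then $z(\lambda+\varrho)\chi_\lambda(t')=0$ for all dominant $\lambda$. The points $wt'$ with $w\in W'$ are distinct, so Weyl's character formula forces $z=0$.
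\end{proof}

\begin{proposition}\label{prp:classical}
We have $\rH_i(\sX(\Ha^\cl_s))\cong\rH^{d_s-i}(\Ma_{t,s};\C)$.
\end{proposition}

\begin{proof}
We first compute the associated graded complex. Since $\rH_2(\Sigma,\partial\Sigma;\ad)=\rH^0(\Sigma;\ad)=0$, the space $\ft^r=\rH_1(\partial\Sigma;\ad)$ spans a subbundle $\mathcal V\subset\rH_1(\Sigma;\ad)$ of rank $rl$. It splits off, because $\Ma_{t,s}$ is the quotient of an affine variety by a reductive group. So $\rH_*(\gr\sN_t)$ is free over $\wedge^*(\ft^r)$. By Lemma~\ref{lem:delta}, the K\"unneth spectral sequence of $\gr\sX=\gr\delta\Lo_{\gr\sB_t}\gr\sN_t$ collapses, and
\[
\rH_i(\gr\sX)=\Gamma\big(\Ma_{t,s},\wedge^i(\rH_1(\Sigma;\ad)/\mathcal V)\big)\ .
\]
For both $\sN_t$ and $\sX$, the graded piece of order $i$ has homology only in degree $i$. So their homology is that of the first pages $E^1(\sN_t)$ and $E^1(\sX)$ of their spectral sequences. The complex $E^1(\sX)$ is the quotient of $E^1(\sN_t)$ by the ideal generated by $\mathcal V$.

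Next we determine the differential of $E^1(\sN_t)$. On each band, the bar construction resolves the coend $\int^VV^\vee\boxtimes V$ by free bimodules. By the Yoneda lemma and the Peter-Weyl theorem, this coend is the algebra $\mathcal O(G')\otimes U(\fg')$ of differential operators on $G'$. The two sides of the band correspond to left and right multiplication, and its two ends to left- and right-invariant vector fields. A strand running along one side multiplies from that side by its matrix coefficients.

Let $Y=G'^{\,2m}$ be the space of parallel transports along the sides of the bands. The group $\Ga=G'^{\,2m}$ of gauge transformations at the corners acts on it. Let $Y_0\cong G'^{\,m}$ be the locus where the two sides of each band agree. The product of the $m$ coends is then the D-module $\mathcal B_{Y_0}$ of delta functions along $Y_0\subset Y$. The derived tensor product of bimodules at a corner is Lie algebra homology for the corresponding factor of $\Ga$. The functor $\Ha(1,-)$ takes invariants under the diagonal $G'\subset\Ga$. Hence $\sN$ is quasi-isomorphic to the relative Chevalley-Eilenberg complex
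\[
C_\bullet\big(\operatorname{Lie}\Ga,G';\mathcal B_{Y_0}\big)\ ,
\]
with $A$ acting by invariant functions of the boundary holonomies. This identification respects the filtrations. On associated graded objects it only changes the resolutions used to compute a derived tensor product of commutative algebras. So it respects the products in~\eqref{eq:graded}.

Applying $\C_t\Lo_A-$ restricts $\mathcal B_{Y_0}$ to a finite union of orbits $\Ga/T^r$. They are transversal to $Y_0$ by Lemma~\ref{lem:geometry}. For each orbit, take the preimage of $Y_0$ in $G'\backslash\Ga$, and let $P$ be the disjoint union of these. It is a smooth affine variety with $P/T^r=\Ma_{t,s}$. The complex $\sN_t$ is now the $T^r$-invariant part of the Spencer complex of the delta functions along $P$. Its first page is the $T^r$-invariant part of the Spencer complex $\omega_P\otimes\wedge^iT_P$ of $P$. That is,
\[
E^1_i(\sN_t)=\Omega^{\dim P-i}(P)^{T^r}
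\]
with the de Rham differential. The unit corresponds to an invariant volume form $\mathrm{vol}$, and the product to the wedge product of polyvector fields.

Finally we locate $\mathcal V$ inside $T_P$. The quotient map to $E^1(\sX)$ is a chain map which is bijective in degree zero. So $d(f\,\iota_v\mathrm{vol})=0$ for every section $v$ of $\mathcal V$ and every invariant function $f$, and thus $v(f)=0$. Invariant functions separate the $T^r$-orbits, since all stabilisers are finite. Hence $\mathcal V$ is tangent to the orbits, and by its rank it is the whole vertical tangent bundle. Contraction with a basis of $\ft^r$ now identifies $E^1_i(\sX)$ with the basic forms of degree $d_s-i$. This is the algebraic de Rham complex of $\Ma_{t,s}$, which computes its singular cohomology.
\end{proof}

\section{Localisation at holonomies of finite order}\label{sec:localisation}

In this section we show that $\sX(\Ha)$ is the sum of its completions, and we deduce the main theorem. We return to the field $\kk$ and treat cases (q) and (c) together. Let $S\subset A$ be the multiplicative set of those $g\in(\kk^\circ[\Lambda]^W)^{\otimes r}$ for which $g(t)$ is a unit of $\kk^\circ$. Call a maximal ideal of $Z$ \emph{special} if it comes from a point $sq^\mu$ with $s\in\Theta$ and $\mu\in\Lambda_\Q$ in case (q), or from a point of $\Lambda_\Q$ in case (c).

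\subsection{The support of the string-net complex}

The next proposition quantises a simple fact about local systems on $\Sigma\times\Sone$. If the holonomy along $\Sone$ moves in a family, then the local system reduces to a Levi subgroup, and its boundary holonomies are not generic.

\begin{proposition}\label{prp:support}
Every non-zero subquotient $E=E_1/E_2$ of the $\rH_0(\sB)$-module $\rH_i(\sN)$ contains a non-zero vector which is killed by an element of $S$ or by a special ideal.
\end{proposition}

\begin{proof}
Choose an associated prime $\fp\subset Z$ of $E$ with $\dim Z/\fp$ minimal, and a vector $v\in E$ with annihilator $\fp$. We may assume that $\fp$ is not special. Let $x$ be a point of $\TT$ over $\fp$.

\emph{Step 1: choice of a Levi subgroup.} By~\eqref{eq:tor}, the actions of $Z$ at the two ends of a side of the $j$-th band agree on homology, up to $d_j$. By~\eqref{eq:support}, the actions at any two corners differ by a translation. Hence $d_jx\in W'x+\Lambda$ for all $j$. So the group
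\[
\Gamma=\{\gamma\in W'\rtimes D\mid\gamma x\in x+\Lambda\}
\]
surjects onto $D$. If the resonant weights at $x$ had finite index in $\Lambda$, then $\fp$ would therefore be special. So there is a cocharacter $\nu\neq0$ orthogonal to all of them. As in~\eqref{eq:stabiliser}, $\Gamma$ fixes $\nu$. Conjugate $x$ and $\nu$ by $W'$ so that $\nu$ is dominant for $G'$. Then $\nu$ is $D$-invariant and $x\in\TT_\nu$.

Let $w\in W$ be the shortest element for which $w^{-1}\nu$ is dominant for $G$. It is fixed by $D$. Choose a $D$-orbit of simple roots not orthogonal to $w^{-1}\nu$, and let $\varpi$ be the $w$-translate of the sum of the corresponding fundamental weights. Then $\varpi$ is the weight of a $D$-invariant one-dimensional module $\chi$ over $L=Z_{G'}(\nu)$.

\emph{Step 2: the abelian boundary loop.} By Lemma~\ref{lem:basechange},
\[
\rH_i(\sN(\Ha_\nu))=Z_\nu\otimes_Z\rH_i(\sN)=Z_\nu\otimes_{Z_L}\rH_i(\sN(\Ha_L))\ .
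\]
Let $y$ be the operator on this space given by the loops $[\id_\chi]$ along all $r$ boundary circles. It replaces each label $V$ by $\chi\otimes V\otimes\chi^\vee=V$, and each morphism $f$ by $\tau(f)=\id_\chi\otimes f\otimes\id_{\chi^\vee}$. In addition, it inserts powers of the pivotal isomorphism of $\chi$ at the corners. By Lemma~\ref{lem:dimension}, each inserted factor has the form $\tau(u')/u'$ with $u'\in Z_\nu^\times$, up to a power of $q$. Therefore
\[
y=c\,\mathbf u^{-1}\,\tau\,\mathbf u\ ,
\]
where $c\in q^\Q$ and $\mathbf u$ is a product of units of $Z_\nu$ acting at various corners.

The functor $\tau$ is defined already on $\Ha_L$. It is induced by the automorphism of $U_L$ which translates the Cartan part by $-\varpi$. So it acts on $\sN(\Ha_L)$ locally finitely, with eigenvalues in $q^\Q$. Let $F$ be $\mathbf u^{-1}$ times the image of $\rH_i(\sN(\Ha_L))$. This is a $Z_L$-submodule which generates $\rH_i(\sN(\Ha_\nu))$ over $Z_\nu$. Each vector of $F$ is killed by a product of operators $y-c'$ with $c'\in q^\Q$. In $(\kk[\Lambda]^{W_L})^{\otimes r}$ the element $y-c'$ divides
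\[
\prod_{(w_1,\dots,w_r)\in W^r}\big(e^{w_1\varpi}\otimes\dots\otimes e^{w_r\varpi}-c'\big)\ .
\]
This product lies in $S$, because $t$ is generic and $c'\equiv1$ modulo $\hbar$. So each vector of $F$ is killed by an element of $S$.

\emph{Step 3: descent.} Lift $v$ to $\tilde v\in E_1$. Choose $f\in Z_L$, invertible in $Z_\nu$, with $f\tilde v\in F$. The fibre of $Z_\nu$ at $\fp$ is a localisation of the Artinian fibre of $Z_L$, hence a quotient of it. So there are $f'\in Z_L$ and $z\in Z\setminus\fp$ with $z-f'f\in\fp Z_\nu$. It follows that $z\tilde v\in F+Z_\nu E_2$. The subspace $Z_\nu E_2$ is stable under $\rH_0(\sB)$, because the isomorphism of Proposition~\ref{prp:levi} holds for both actions of $Z$. By Step 2 there is thus $g\in S$ such that $gzv$ maps to zero in $Z_\nu\otimes_ZE$.

By~\eqref{eq:support}, the submodule of $E$ generated by $v$ is supported on the closures of the points $x+\mu$, $\mu\in\Lambda$. By the minimality of $\dim Z/\fp$, its associated primes are images of these points themselves. They all come from $\TT_\nu$, so this submodule injects into $Z_\nu\otimes_ZE$. Hence $gzv=0$. On the other hand $zv\neq0$, because $z\notin\fp$.
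\end{proof}

\begin{corollary}\label{cor:vanishing}
Let $\sQ$ be a bounded complex of right $\rH_0(\sB)$-modules on whose homology $S$ acts invertibly. Assume that $\sQ\Lo_ZZ/\fp=0$ for every special ideal $\fp$. Then $\sQ\Lo_\sB\sN=0$.
\end{corollary}

\begin{proof}
Let $\mathcal T$ be the class of $\rH_0(\sB)$-modules all of whose non-zero subquotients contain a vector as in Proposition~\ref{prp:support}. It is closed under subquotients and extensions. Consider the following \emph{test modules}: the cones of right multiplication by $g\in S$ on $\sB$, and the modules $\sB\Lo_ZZ/\fp$ for special $\fp$. They are killed by $\sQ\Lo_\sB-$.

Their homology lies in $\mathcal T$. For the second kind this follows from~\eqref{eq:support}, since translates of special points are special. For the first kind in case (q), use the second part of Proposition~\ref{prp:reduction}. It shows that each element of the kernel or cokernel of right multiplication by $g$ on $\rH_*(\sB)$ is killed on the left by a $W^r$-invariant product of translates of $g$. Such a product lies in $S$. In case (c) a power of $g$ suffices, because the commutator with $g$ lowers the order.

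Suppose that $\rH_n(\sQ\Lo_\sB E)\neq0$ for some $E\in\mathcal T$, and take $n$ minimal. The module $E$ has an exhaustive well-ordered filtration whose quotients are generated by vectors as in Proposition~\ref{prp:support}. So we may assume that $E$ is generated by one such vector. Then a test module maps onto $E$. The homotopy fibre $E'$ of this map has homology in $\mathcal T$, in degrees $\geq0$. Hence $\rH_n(\sQ\Lo_\sB E)=\rH_{n-1}(\sQ\Lo_\sB E')=0$, a contradiction. Thus $\sQ\Lo_\sB-$ kills $\mathcal T$, and with it all homology groups of $\sN$.
\end{proof}

\subsection{The localisation theorem}

By Lemma~\ref{lem:basechange}, $\delta\otimes_ZR$ is a right module over $\widehat\sB^1\otimes\sB^2\otimes\dots\otimes\sB^r$, and hence over $\sB$.

\begin{lemma}\label{lem:invertible}
The set $S$ acts invertibly on $\delta$ and on $\delta\otimes_ZR$.
\end{lemma}

\begin{proof}
Write $\delta=\delta^1\otimes\dots\otimes\delta^r$. The boundary loops act on $\delta^i$ locally finitely, with eigenvalues given by points of $T(\kk^\circ)$ congruent to $t_i$ modulo $\hbar$. In case (q) this follows from Proposition~\ref{prp:reduction}, and in case (c) from the order filtration. This proves the first claim.

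It also reduces the second claim to the action of the loops along the first circle on $\delta^1\otimes_ZR=\kk_{t_1}\otimes\HH_0(\widehat\Ha)$. By Proposition~\ref{prp:local} we may assume that we are in case (c). Let $E^\circ\subset\delta^1\otimes_ZR$ be spanned by the classes of endomorphisms in $\widehat\Ha^\circ$. By Lemma~\ref{lem:delta}, $\gr\delta^1$ is finite over $\gr Z$. So $E^\circ$ is a finitely generated $R^\circ$-lattice, and in particular it is $\hbar$-adically complete.

For an endomorphism $f$ in $\widehat\Ha^\circ$, the endomorphisms $f\otimes\id_V$ and $\id_V\otimes f$ are conjugate modulo $\hbar$. So $[\id_V]$ acts on $E^\circ/\hbar E^\circ$ as the value of the character of $V$ at $t_1$. Every $g\in\kk^\circ[\Lambda]^W$ for which $g(t_1)$ is a unit therefore acts invertibly on $E^\circ$.
\end{proof}

\begin{theorem}\label{thm:localisation}
There are quasi-isomorphisms
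\[
\sX(\Ha)\simeq\bigoplus_{s\in\Theta}\sX(\widehat\Ha_s)\qquad\text{and}\qquad\sX(\Ha_s^\cl)\simeq\sX(\widehat\Ha_s^\cl)\ .
\]
\end{theorem}

\begin{proof}
Put $\sB'=\widehat\sB^1\otimes\sB^2\otimes\dots\otimes\sB^r$. Lemma~\ref{lem:basechange} gives $\delta\Lo_\sB\sB'\simeq\delta\otimes_ZR$ and $\sB'\Lo_\sB\sN\simeq\widehat\sN$. It also shows that $\delta\Lo_\sB\widehat\sB$ is concentrated in degree zero, where it is the module $\delta$ of $\widehat\Ha$. Hence
\[
(\delta\otimes_ZR)\Lo_\sB\sN\simeq\delta\Lo_\sB\widehat\sN\simeq\sX(\widehat\Ha)\ .
\]
In case (q), consider the maps of right $\rH_0(\sB)$-modules
\[
\delta\longrightarrow\prod_{s\in\Theta}\delta\otimes_ZR_s\longleftarrow\bigoplus_{s\in\Theta}\delta\otimes_ZR_s\ .
\]
By Lemma~\ref{lem:invertible}, $S$ acts invertibly on all three terms. For a special ideal $\fp$, the ring $R_s\otimes_ZZ/\fp$ is $Z/\fp$ if $\fp$ reduces to $s$ modulo $\hbar$, and is zero otherwise. The functor $-\Lo_ZZ/\fp$ is computed by a finite Koszul complex, so it commutes with products. It therefore turns both maps into quasi-isomorphisms. By Corollary~\ref{cor:vanishing}, applied to their cones, so does $-\Lo_\sB\sN$. In case (c) the same argument applies to the single map $\delta\to\delta\otimes_ZR$.
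\end{proof}

\subsection{Hochschild homology and orbifold cohomology}

\begin{theorem}\label{thm:main}
Let $G$ be simply connected and semisimple, and let $D\subset\Out(G)$. Let $\Sigma$ be a compact connected oriented surface with non-empty boundary, other than a disk, equipped with a connected principal $D$-bundle trivialised over $\partial\Sigma$. Let $t$ be generic. Then for all $i$
\[
\HH_i(\Ca_t)\;\cong\;\bigoplus_{s\in\Theta}\rH^{d_s-i}(\Ma_{t,s};\kk)\;=\;\rH^{d-i}_{\mathrm{orb}}(\Ma_t;\kk)\ ,
\]
where $d=\dim\Ma_t$ and $\rH^*_{\mathrm{orb}}$ is Chen-Ruan cohomology.
\end{theorem}

\begin{proof}
Proposition~\ref{prp:reduction}, Theorem~\ref{thm:localisation} and Corollary~\ref{cor:local} give
\[
\CC(\Ca_t)\simeq\sX(\Ha)\simeq\bigoplus_s\sX(\widehat\Ha_s)\simeq\bigoplus_s\sX(\widehat\Ha^\cl_s)\simeq\bigoplus_s\sX(\Ha_s^\cl)\ .
\]
The homology of the last term is computed in Proposition~\ref{prp:classical}. By Lemma~\ref{lem:geometry} the $\Ma_{t,s}$ make up the inertia stack of $\Ma_t$. Since $\Ma_t$ is symplectic, the degree shift of $\Ma_{t,s}$ in Chen-Ruan cohomology is its codimension $d-d_s$.
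\end{proof}

With Remark~\ref{rem:field} we obtain the following numerical form.

\begin{corollary}
Let $q\in\C$ be transcendental over $\Q(t)$. Then $\HH_*(\Ca_t)$ is finite-dimensional and vanishes in degrees above $\dim\Ma_t$. The dimension of the space of traces on $\Ca_t$ is the sum of the middle Betti numbers of the $\Ma_{t,s}$, taken over the vertices $s$ of the $D$-fixed part of the alcove.
\end{corollary}

\begin{example}\label{ex:sln}
For $G=SL_n$ and trivial $D$, the vertices of the alcove are the $n$ central elements. So $\HH_i(\Ca_t)$ consists of $n$ copies of $\rH^{d-i}$ of the smooth $SL_n$-character variety. For unitary $t$ this variety is diffeomorphic to a moduli space of parabolic Higgs bundles, by non-abelian Hodge theory~\cite{Sim}. For $n=2$ and the four-punctured sphere it is an affine cubic surface, and $\HH_0$, $\HH_1$, $\HH_2$ have dimensions $10$, $0$, $2$. These are twice the values found by Oblomkov~\cite{Obl} for the crossed product of the quantum torus with $\mathbb Z_2$. The factor two reflects the splitting of $\Ca_t$ into an even and an odd part.
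\end{example}

\begin{example}
For $G=SL_3$ and a non-trivial $\Out(G)$-bundle, the fixed part of the alcove is a segment. Its endpoints are $1$ and $s=\operatorname{diag}(-1,1,-1)$. Besides the cohomology of the twisted $SL_3$-character variety, $\HH_*(\Ca_t)$ contains that of a twisted character variety for $G_s\cong GL_2$. This summand has no untwisted counterpart. It is allowed because the diagram automorphism inverts the centre of $GL_2$.
\end{example}

\end{document}
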